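\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\poly}{\mathsf{poly}}

\title{An Optimal Algorithmic Bound for the Euclidean Steinitz Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Euclidean Steinitz problem asks to order $n$ vectors in the unit ball of $\R^d$, with sum zero, so that every partial sum is short. A recent breakthrough \cite{Ope26} shows that an ordering with the optimal bound $O(\sqrt d)$ always exists. The known polynomial time algorithms, however, only guarantee $O(d)$ or $O(\sqrt d+\sqrt{\log n})$.

\smallskip
We give a polynomial time algorithm that attains $O(\sqrt d)$ for all $n$ and $d$. In the range of $d$ that was open, it runs in time $n^{1+o(1)}$.
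\end{abstract}

\tableofcontents

\section{Introduction}

Let $v_1,\ldots,v_n\in\R^d$ have norm at most $1$ and sum zero. The \emph{Steinitz problem} asks for a permutation $\pi$ of $[n]$ that makes
\[
\max_{j\in[n]}\Big\|\sum_{i\le j}v_{\pi(i)}\Big\|
\]
small. Its companion is the \emph{prefix discrepancy} problem, in which the order is fixed and one chooses signs $x\in\{\pm1\}^n$ to make $\max_j\|\sum_{i\le j}x_iv_i\|$ small. Chobanyan \cite{Cho94} showed that bounds for the second problem transfer to the first, and the transfer is efficient \cite{HS14}.

\medskip\noindent\textbf{The Euclidean Steinitz Conjecture.}
Steinitz \cite{Ste13} proved that there is a bound depending only on $d$, and Grinberg and Sevastyanov \cite{GS80} obtained the bound $d$ for every norm. For the Euclidean norm, the vertices of a regular simplex give a lower bound of $\Omega(\sqrt d)$, and this was long conjectured to be the truth.

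\medskip\noindent\textbf{Non-Constructive Methods.}
Banaszczyk \cite{Ban12} proved the bound $O(\sqrt d+\sqrt{\log n})$ for both problems. This left open the case where the number of vectors is more than exponential in the dimension. That case was settled in September 2026 by OpenAI \cite{Ope26}, with a proof that signs of prefix discrepancy $O(\sqrt d)$ always exist.

\medskip\noindent\textbf{Algorithmic Methods.}
The argument of \cite{GS80} is linear algebraic and runs in polynomial time. Bansal and Garg \cite{BG17} gave an algorithm with bound $O(\sqrt{d\log n})$. Dutta, Jha and Jiang \cite{DJJ26} reached $O(\sqrt d)$ when $d\ge\log^7n$, building on the decoupling technique that Bansal and Jiang \cite{BJ25,BJ26} developed for the Beck-Fiala and Koml\'os problems. The online algorithm of Aden-Ali \cite{Ade26}, which followed \cite{KRR24}, produces subgaussian prefix sums and so matches Banaszczyk's bound. To our knowledge, the best polynomial time guarantee has thus been
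\[
O\big(\min\{d,\ \sqrt d+\sqrt{\log n}\}\big).
\]
In particular, for $d\le\sqrt{\log n}$ no efficient algorithm improved on the order of Steinitz's original bound. Dynamic programming does find an ordering with the bound of \cite{Ope26}, but takes time $n^{O(d)}$.

\subsection{Our Result and Approach}

We close this gap. Throughout, logarithms are to base $2$, and running times count arithmetic operations on real numbers.

\begin{theorem}[Algorithmic Euclidean Steinitz bound]\label{thm:main}
There is a randomized algorithm that, given $v_1,\ldots,v_n\in\R^d$ with $\|v_i\|_2\le1$ and $\sum_iv_i=0$, finds in expected time $\poly(n,d)$ a permutation $\pi$ such that
\[
\max_{j\in[n]}\Big\|\sum_{i\le j}v_{\pi(i)}\Big\|_2=O(\sqrt d).
\]
If $d<\log^7n$, the expected running time is $n^{1+o(1)}$.
\end{theorem}

The bound is optimal up to an absolute constant. Our proof uses the existence theorem of \cite{Ope26} as a black box. It also relies on the freedom to choose the order, and it does not give a polynomial time algorithm for prefix discrepancy in a fixed order. We leave that problem open.

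\medskip\noindent\textbf{Our Approach in a Nutshell.}
We reduce the problem to instances with only $\poly(d,\log n)$ vectors, at a constant factor loss. Each vector is to receive a time in $[0,1]$, and we narrow down these times over many scales. An eigenvector of $\sum_iv_iv_i^\top$ with eigenvalue $\lambda$ has a natural scale $1/\lambda$. At much coarser scales there are enough vectors to erase errors in this direction, and at much finer scales almost no error is created in it. So each direction is charged at only $O(1)$ scales, and the charges add in squares. The small instances are either high-dimensional, where known algorithms are optimal, or so low-dimensional that dynamic programming is cheap.

\subsection{Roadmap}
Section \ref{sec:overview} explains the ideas informally, starting from a simple algorithm with a weaker bound. Section \ref{sec:proof} contains the algorithm and its full analysis, and does not depend on Section \ref{sec:overview}.

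\subsection{Further Related Works}

\noindent\textbf{The Beck-Fiala and Koml\'os Problems.}
After the progress in \cite{BJ25,BJ26}, both conjectures were proved by Guo, Fang and Lu \cite{GFL26a}; see \cite{KL26} for an elementary proof. Polynomial time algorithms followed \cite{GFL26b,AS26}, and we use one as a subroutine. These results control only the final sum.

\medskip\noindent\textbf{Applications and Variants.}
The Steinitz lemma is used in scheduling \cite{Sev94}, integer programming \cite{EW20} and herding \cite{HS14}. An online version was introduced by Russo and Wei \cite{RW26}.

\section{Overview of Ideas}\label{sec:overview}

Think of an ordering as an assignment of times $T_v\in[0,1]$, and of its partial sums as a trajectory $S(s)=\sum_{v:T_v\le s}v$. We also allow a vector to \emph{float} in an interval, in which case it is added at a uniform rate over that interval. If all vectors float in $[0,1]$, the trajectory is identically zero.

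\subsection{An $O(\sqrt d\log n)$ Bound}
Any set of vectors in the unit ball can be split into two nearly equal halves whose sums differ by $O(\sqrt d)$. Let one half float in $[0,1/2]$ and the other in $[1/2,1]$, and recurse. Each split adds to the trajectory a tent function of height $O(\sqrt d)$. Every time lies under $O(\log n)$ tents, which gives the bound $O(\sqrt d\log n)$.

The height of a single tent cannot be reduced in general. The loss comes from paying for all $d$ directions at every level.

\subsection{Our Main Ideas}
Choose coordinates in which $\sum_vvv^\top$ is diagonal, with entries $\lambda_a$. If the splits also balance second moments, then the vectors floating in an interval of length $w$ have second moment about $w\lambda_a$ in coordinate $a$. Call $a$ \emph{fast} at this scale if $w\lambda_a$ is very large, \emph{slow} if it is very small, and \emph{critical} otherwise. As $w$ decreases, every coordinate goes from fast to critical to slow.

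\medskip\noindent\textbf{Handling Fast Coordinates.}
A slight bias in a split moves the trajectory far in a fast coordinate. So whenever we create a new endpoint, we reset its fast coordinates to $O(1)$. Errors in these coordinates do not accumulate.

\medskip\noindent\textbf{Handling Slow Coordinates.}
Second moments cannot be divided evenly when one vector carries a noticeable share of them in some direction. We remove such vectors and \emph{pin} them, that is, we give them their final times at once. Only $\poly(d,\log n)$ vectors are pinned in each interval. The second moments of the others keep shrinking, so errors in a slow coordinate decay geometrically.

\medskip\noindent\textbf{Handling Critical Coordinates.}
The two arguments above need $w\lambda_a$ to differ from $1$ by a factor $\poly(d,\log n)$. With binary splits, a coordinate would stay critical for an unbounded number of levels. We therefore split each interval into $B=\poly(d,\log n)$ parts at once. If $k_r$ coordinates are critical at level $r$, then $\sum_rk_r=O(d)$. Ordering the pinned vectors of one interval is a small Steinitz instance in these $k_r$ coordinates, which we solve with error $O(\sqrt{k_r})$.

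This ordering ignores the fast coordinates of the pinned vectors. A few levels later, however, their times lie in different intervals, and the resets have erased all but a single jump. The total error is then $O\big((d+\sum_rk_r)^{1/2}\big)=O(\sqrt d)$.

\section{Proof of Our Result}\label{sec:proof}

Sets of vectors are indexed, so repetitions are allowed, and all vectors in them have length at most $1$. For a set $U$, write
\[
\sigma(U):=\sum_{v\in U}v,\qquad A(U):=\sum_{v\in U}vv^\top .
\]
Let $\phi(v):=(v,vv^\top)\in\R^D$, where $D:=d+d^2$, and let $\|x\|_Q:=(x^\top Qx)^{1/2}$. For symmetric matrices, $X=Y\pm E$ means $-E\preceq X-Y\preceq E$. The letters $C_0,C_1,\ldots$ denote absolute constants.

\subsection{Rounding Tools}

We use three known results.

\begin{fact}[\cite{Ope26}]\label{fact:exist}
For any $u_1,\ldots,u_m$ in the Euclidean unit ball of $\R^k$, there is $x\in\{\pm1\}^m$ with $\max_j\|\sum_{i\le j}x_iu_i\|_2=O(\sqrt k)$.
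\end{fact}

\begin{fact}[\cite{DJJ26}]\label{fact:high}
If $k\ge\log^7m$, then signs satisfying the bound in Fact \ref{fact:exist} can be found in randomized polynomial time.
\end{fact}

\begin{fact}[\cite{GFL26b}]\label{fact:komlos}
Given $u_1,\ldots,u_m$ in the Euclidean unit ball of $\R^k$, one can find in polynomial time $x\in\{\pm1\}^m$ with $\|\sum_ix_iu_i\|_\infty=O(1)$.
\end{fact}

The output in Fact \ref{fact:high} can be checked, so we may repeat that algorithm until it succeeds. The first two facts give our solver for small instances.

\begin{lemma}[Small instances]\label{lem:small}
Given $u_1,\ldots,u_m$ in the unit ball of $\R^k$, one can find a permutation $\pi$ with
\[
\Big\|\sum_{i\le j}u_{\pi(i)}-\frac jm\sum_{i\le m}u_i\Big\|_2\le C_1\sqrt k\qquad\text{for all }j.
\]
The expected time is $\poly(m,k)$ if $k\ge\log^7m$, and $2^{O(\log^8m)}$ otherwise.
\end{lemma}

\begin{proof}
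Subtracting the mean and dividing by $2$, we may assume that the sum is zero.

We first find signs of prefix discrepancy at most $E=O(\sqrt k)$ for any given order. If $k\ge\log^7m$, use Fact \ref{fact:high}. Otherwise, round all coordinates toward zero to multiples of $1/(mk)$. This changes each signed prefix sum by at most $1$, and these sums now take at most $(2m^2k+1)^k=2^{O(\log^8m)}$ values. Dynamic programming over these values finds optimal signs for the rounded vectors, and Fact \ref{fact:exist} bounds the optimum.

Next we apply Chobanyan's rearrangement \cite{Cho94,HS14}. Suppose that the partial sums in the current order have length at most $\Delta$. List the vectors with sign $+1$ in order, followed by those with sign $-1$ in reverse order. As the total is zero, each new partial sum has the form $\pm\frac12\big(\sum_{i\le j}u_i\pm\sum_{i\le j}x_iu_i\big)$, and so has length at most $(\Delta+E)/2$. Initially $\Delta\le m$, so $\lceil\log m\rceil$ rounds give the bound $E+1$.
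\end{proof}

The next lemma is the linear algebraic argument of \cite{BF81,BG81}. A \emph{fractional partition} of $U$ into $\ell$ classes is an array $x_{v,i}\ge0$ with $\sum_ix_{v,i}=1$ for each $v\in U$. Call $v$ \emph{split} if $x_{v,i}>0$ for at least two classes $i$.

\begin{lemma}[Few split vectors]\label{lem:split}
Given a fractional partition $x$ into $\ell$ classes, one can find in time $|U|\,\poly(\ell,d)$ a fractional partition $x'$ with at most $\ell D$ split vectors, such that $\sum_vx'_{v,i}\phi(v)=\sum_vx_{v,i}\phi(v)$ for all $i$.
\end{lemma}

\begin{proof}
Take any $\ell D+1$ split vectors, if there are that many. For each one, introduce a variable that shifts mass between two classes in which it has positive mass. Preserving the sums imposes $\ell D$ homogeneous linear equations, so there is a nonzero solution. Move along it until some entry becomes zero. Zero entries never change again, so there are at most $\ell|U|$ such steps.
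\end{proof}

\begin{lemma}[Rounding a fractional subset]\label{lem:subset}
Given $y\in[0,1]^H$, one can find in time $|H|\,\poly(d)$ a subset $L\subseteq H$ and a vector $\alpha\in[-1,1]^H$ with at most $2D$ nonzero entries, such that
\[
\sum_{v\in L}\phi(v)=\sum_{v\in H}(y_v+\alpha_v)\phi(v)\qquad\text{and}\qquad\Big\|\sum_{v\in H}\alpha_vv\Big\|_\infty\le C_2 .
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:split} with two classes replaces $y$ by $y'\in[0,1]^H$ with at most $2D$ fractional entries, without changing $\sum_vy_v\phi(v)$. We round these entries bit by bit, as in \cite{LSV86}. Let $b=\lceil\log(2D)\rceil$. First round each entry to the nearest multiple of $2^{-b}$, which moves $\sum_vy'_vv$ by at most $1$. Then, for $j=b,\ldots,1$, apply Fact \ref{fact:komlos} to the vectors whose entries are odd multiples of $2^{-j}$, and change those entries by $\pm2^{-j}$ according to the signs. The entries stay in $[0,1]$, and the total error in $\ell_\infty$ is $O(1)$. The result is the indicator vector of a set $L$, and we take $\alpha=\mathbf 1_L-y'$.
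\end{proof}

\subsection{The Algorithmic Framework}

Let $n\ge2$. Input vectors of length less than $1/n$ are set aside until Section \ref{sec:together}. Let $V$ be the set of the remaining vectors. Its sum need not be zero.

\begin{assumption}\label{ass}
The matrix $\Lambda:=I+A(V)$ is diagonal, with entries $\lambda_1,\ldots,\lambda_d\in[1,n+1]$.
\end{assumption}

This is arranged by an orthogonal change of coordinates.\footnote{An approximate diagonalization suffices. If the off-diagonal part has operator norm at most $1/100$, let $\Lambda$ be the diagonal part. Then (I1) below holds with extra factors $0.99$ and $1.01$ on $\Lambda$, which fit within the slack in \eqref{eq:params}.}

\medskip\noindent\textbf{Parameters.}
Fix $C_0\ge\max\{100,C_2+4\}$, and set
\[
B:=\lceil C_0d^2\log n\rceil,\qquad R:=\lceil\log n\rceil,\qquad\delta:=20/B .
\]
Then $D\le B/50$ and $R\le B/50$. In particular $R\delta\le0.4$, so
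\begin{equation}\label{eq:params}
(1+\delta)^R\le e^{0.4}<2\qquad\text{and}\qquad(1-\delta)^R\ge0.6>1/2 .
\end{equation}
For a set $U$, write $M_r(U):=A(U)+B^{-r}I$.

\medskip\noindent\textbf{Cells and the Trajectory.}
The \emph{level-$r$ grid} consists of the multiples of $B^{-r}$ in $[0,1]$. A \emph{level-$r$ cell} is an interval $J=(x,x+B^{-r}]$ between consecutive grid points. Let $u_J(s)\in[0,1]$ be the fraction of $J$ lying to the left of $s$.

The algorithm runs in stages $r=0,\ldots,R-1$. At the start of stage $r$, each $v\in V$ is either \emph{pinned} at a time $T_v$ or \emph{floating} in a level-$r$ cell. Let $V_J$ be the set of vectors floating in $J$. The \emph{trajectory} at this moment is
\[
S_r(s):=\sum_{v\text{ pinned}}\mathbf 1[T_v\le s]\,v+\sum_Ju_J(s)\,\sigma(V_J)-s\,\sigma(V),\qquad s\in[0,1].
\]
Initially all vectors float in $(0,1]$, so $S_0\equiv0$.

\medskip\noindent\textbf{Fast, Critical and Slow Coordinates.}
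The \emph{band} of coordinate $a$ is $p(a):=\lfloor\log_B\lambda_a\rfloor\in\{0,\ldots,R\}$. At stage $r$, we call $a$
\begin{itemize}
\item \emph{fast} if $p(a)\ge r+20$,
\item \emph{critical} if $r-5\le p(a)\le r+23$,
\item \emph{slow} if $p(a)\le r-6$.
\end{itemize}
The overlap between the first two ranges is intentional. Let $F_r$ and $Q_r$ be the projections onto the fast and the critical coordinates, and let $k_r$ be the rank of $Q_r$. Each coordinate is critical in at most $29$ stages, so
\begin{equation}\label{eq:sumk}
\sum_rk_r\le29d .
\end{equation}

\subsection{Formal Definition of the Process}\label{sec:process}

In stage $r$, we do the following for each level-$r$ cell $J$. Let $s_0<\cdots<s_B$ be the level-$(r+1)$ grid points in the closure of $J$, and let $J_i:=(s_{i-1},s_i]$.

\medskip\noindent\textbf{Step 1: Removing Heavy Vectors.}
Start with $U=V_J$. As long as some $v\in U$ has $v^\top M_r(U)^{-1}v>B^{-4}$, move one such vector from $U$ to a set $P_J$. From now on, $U$ denotes the final set and $M:=M_r(U)$. Thus
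\begin{equation}\label{eq:light}
\|v\|_{M^{-1}}\le B^{-2}\quad\text{and}\quad vv^\top\preceq B^{-4}M\qquad\text{for all }v\in U .
\end{equation}

\medskip\noindent\textbf{Step 2: Pinning.}
Order $P_J$ by applying Lemma \ref{lem:small} to the vectors $Q_rv$, or arbitrarily if $k_r=0$. Divide $J$ into $|P_J|$ equal slots. Pin the $j$th vector at a point in the interior of the $j$th slot that lies on the level-$(r+5)$ grid but not on the level-$(r+4)$ grid.

Let $Y_r$ be the change that this step, over all cells, makes to the trajectory. On the closure of $J$,
\[
Y_r(s)=\sum_{v\in P_J}\big(\mathbf 1[T_v\le s]-u_J(s)\big)v .
\]
The number of vectors of $P_J$ with $T_v\le s$ differs from $|P_J|\,u_J(s)$ by at most $1$. Hence
\begin{equation}\label{eq:Y}
\|Q_rY_r(s)\|_2\le(C_1+1)\sqrt{k_r}\qquad\text{for all }s .
\end{equation}

\medskip\noindent\textbf{Step 3: Assigning Vectors to Grid Points.}
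Let $\omega_0=\omega_B=1/(2B)$, and $\omega_i=1/B$ for $0<i<B$. Apply Lemma \ref{lem:split} to the fractional partition $x_{v,i}=\omega_i$ of $U$, and put each remaining split vector in an arbitrary class. This gives a partition $U=H_0\cup\cdots\cup H_B$.

\medskip\noindent\textbf{Step 4: Biased Splitting.}
For $0<i<B$, the vectors of $H_i$ will go to the two cells adjacent to $s_i$. Define
\[
e_i:=\sum_{j<i}\sigma(H_j)+\frac12\sigma(H_i)-\frac iB\sigma(U),\qquad g_i:=F_r\big(S_r(s_i)+Y_r(s_i)\big).
\]
Here $e_i$ is the error left by Step 3, and $g_i$ is the part of the trajectory that we want to erase. Put
\[
h_i:=e_i+M(M+I)^{-1}g_i,\qquad N_i:=M_{r+1}(H_i),\qquad y_v:=\frac12-v^\top N_i^{-1}h_i\quad(v\in H_i).
\]
Apply Lemma \ref{lem:subset} to $y$ to obtain $L_i\subseteq H_i$, and let $\xi_i:=\sum_v\alpha_vv$ be its rounding error. With $L_0:=\emptyset$ and $L_B:=H_B$, set
\[
V_{J_i}:=(H_{i-1}\setminus L_{i-1})\cup L_i\qquad(1\le i\le B).
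\]

Let $Z_r$ be the change made by moving the floating vectors to their new cells, so that $S_{r+1}=S_r+Y_r+Z_r$. The function $Z_r$ is continuous, and affine on each level-$(r+1)$ cell. Both $Y_r$ and $Z_r$ vanish on the level-$r$ grid, and
\begin{equation}\label{eq:Z}
Z_r(s_i)=e_i+\sigma(L_i)-\tfrac12\sigma(H_i)\qquad(0<i<B).
\end{equation}
When $V_J$ is empty these steps change nothing, so an implementation skips $J$. The analysis below covers empty cells as well.

\subsection{Controlling the Floating Vectors}

We must check that the points required in Step 2 exist and that $y_v\in[0,1]$ in Step 4. We do so by induction on $r$, together with two invariants for $0\le r\le R$.
\begin{itemize}
\item[(I1)] Every level-$r$ cell $J$ satisfies
\[
(1-\delta)^rB^{-r}\Lambda-B^5I\ \preceq\ M_r(V_J)\ \preceq\ (1+\delta)^rB^{-r}\Lambda .
\]
\item[(I2)] If $s$ is on the level-$r$ grid and $p(a)\ge r+19$, then $|S_r(s)_a|\le C_2+4$.
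\end{itemize}
Both hold for $r=0$, since $M_0(V)=\Lambda$ and $S_0\equiv0$. In the rest of this subsection, we assume that the process has reached stage $r<R$ with the invariants holding so far, and we fix a level-$r$ cell $J$.

Step 1 is a form of outlier removal, and we analyze it by a volume argument as in \cite{BFKV98,DV04}.

\begin{lemma}[Few vectors are pinned]\label{lem:pinned}
We have $|P_J|\le B^5/50$. In particular, Step 2 is well defined.
\end{lemma}

\begin{proof}
Removing $v$ multiplies $\det M_r(U)$ by $1-v^\top M_r(U)^{-1}v<\exp(-B^{-4})$. By (I1) and \eqref{eq:params}, the determinant starts at no more than $(2(n+1)B^{-r})^d$, and it is always at least $B^{-rd}$. So
\[
|P_J|\le B^4d\ln(2n+2)\le2B^4d\log n\le B^5/50 .
\]
Each slot therefore has length at least $50B^{-r-5}$. Its interior contains two consecutive points of the level-$(r+5)$ grid, and they cannot both lie on the level-$(r+4)$ grid.
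\end{proof}

\begin{lemma}[The partition is accurate]\label{lem:partition}
For all $i$, we have $A(H_i)=\omega_iA(U)\pm B^{-2}M$. For $0<i<B$, we also have $\|e_i\|_{M^{-1}}\le1$ and $M/(2B)\preceq N_i\preceq2M/B$.
\end{lemma}

\begin{proof}
Let $x'$ be the fractional partition found in Step 3. It has at most $(B+1)D\le B^2$ split vectors. The matrix $A(H_i)-\omega_iA(U)$ equals $\sum_v(\mathbf 1[v\in H_i]-x'_{v,i})vv^\top$. Only split vectors contribute to this sum, each with a coefficient in $[-1,1]$, so \eqref{eq:light} gives the first claim.

Since $\sum_{j<i}\omega_j+\omega_i/2=i/B$, the vector $e_i$ is likewise a combination of the split vectors. Each coefficient is a difference of two numbers in $[0,1]$. Hence $\|e_i\|_{M^{-1}}\le B^2\cdot B^{-2}=1$. Finally, adding $B^{-r-1}I$ to the first claim gives $N_i=M/B\pm B^{-2}M$.
\end{proof}

The next lemma shows that a small bias erases the fast coordinates, with little effect on the others.

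\begin{lemma}[Erasing fast coordinates]\label{lem:erase}
Let $0<i<B$. Then $|y_v-1/2|\le4/B$ for all $v\in H_i$, so Step 4 is well defined. Moreover,
\begin{equation}\label{eq:erase}
Z_r(s_i)=-g_i+\xi_i+\rho_i,\qquad\text{where }\|\rho_i\|_2\le B^{-1}+3B^{-r/2}.
\end{equation}
\end{lemma}

\begin{proof}
We begin with a crude bound on $g_i$. On the closure of $J$, the function $S_r+Y_r$ is an affine function plus one step for each vector pinned at a time in $J$. In each of the stages $0,\ldots,r$, only the cell containing $J$ pins such vectors, so there are at most $RB^5/50$ of them. Each step deviates from its chord between $s_0$ and $s_B$ by at most $1$. At $s_0$ and $s_B$, the fast coordinates are bounded by (I2). Therefore
\[
\|g_i\|_2\le(C_2+4)\sqrt d+RB^5/50\le B^6 .
\]

Since $A(P_J)\preceq B^5I$, invariant (I1) and \eqref{eq:params} give
\[
2B^5(M+I)\succeq M+2B^5I\succeq\tfrac12B^{-r}\Lambda .
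\]
Thus $(M+I)^{-1}\preceq4B^{r+5}\Lambda^{-1}$. The vector $g_i$ is supported on coordinates with $\lambda_a\ge B^{r+20}$, so
\[
g_i^\top(M+I)^{-1}g_i\le4B^{-15}\cdot B^{12}\le B^{-2}.
\]
Both $M(M+I)^{-2}$ and $(M+I)^{-2}$ are at most $(M+I)^{-1}$. It follows that
\begin{equation}\label{eq:g}
\|M(M+I)^{-1}g_i\|_{M^{-1}}\le B^{-1}\qquad\text{and}\qquad\|(M+I)^{-1}g_i\|_2\le B^{-1}.
\end{equation}
By Lemma \ref{lem:partition}, we get $\|h_i\|_{M^{-1}}\le2$, and also $N_i^{-1}\preceq2BM^{-1}$. Cauchy--Schwarz and \eqref{eq:light} now yield
\[
|v^\top N_i^{-1}h_i|\le2B\,\|v\|_{M^{-1}}\|h_i\|_{M^{-1}}\le4/B .
\]

For the second claim, use $A(H_i)=N_i-B^{-r-1}I$ to write
\[
\sigma(L_i)=\sum_{v\in H_i}y_vv+\xi_i=\tfrac12\sigma(H_i)-h_i+B^{-r-1}N_i^{-1}h_i+\xi_i .
\]
As $h_i=e_i+g_i-(M+I)^{-1}g_i$, substituting into \eqref{eq:Z} gives the identity in \eqref{eq:erase} with
\[
\rho_i=(M+I)^{-1}g_i+B^{-r-1}N_i^{-1}h_i .
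\]
The first term is bounded in \eqref{eq:g}. Since $N_i\succeq B^{-r-1}I$, the squared length of the second term is at most $B^{-r-1}h_i^\top N_i^{-1}h_i\le8B^{-r}$.
\end{proof}

\begin{lemma}[The invariants are preserved]\label{lem:inv}
Both (I1) and (I2) hold with $r+1$ in place of $r$.
\end{lemma}

\begin{proof}
Let $0<i<B$. By Lemmas \ref{lem:subset} and \ref{lem:erase} and by \eqref{eq:light},
\[
A(L_i)=\tfrac12A(H_i)\pm\Big(\frac4BA(H_i)+2DB^{-4}M\Big).
\]
Lemma \ref{lem:partition} gives $A(H_i)\preceq2M/B$, and then
\[
A(L_i)=\frac1{2B}A(U)\pm10B^{-2}M .
\]
The same estimate holds for $H_i\setminus L_i$ by the same calculation, and for $H_0$ and $H_B$ directly by Lemma \ref{lem:partition}. Each child $J'$ of $J$ receives two of these sets. Adding $B^{-r-1}I$, we obtain
\[
\frac{1-\delta}BM\preceq M_{r+1}(V_{J'})\preceq\frac{1+\delta}BM .
\]
Since $M_r(V_J)-B^5I\preceq M\preceq M_r(V_J)$ and $2B^4\le B^5$, this proves (I1).

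For (I2), let $p(a)\ge r+20$, so that $a$ is fast at stage $r$. On the level-$r$ grid, the trajectory has not changed. At a new grid point $s_i$, the term $-g_i$ in \eqref{eq:erase} cancels coordinate $a$ of $S_r(s_i)+Y_r(s_i)$. Hence $|S_{r+1}(s_i)_a|\le\|\xi_i\|_\infty+\|\rho_i\|_2\le C_2+4$.
\end{proof}

\subsection{Discrepancy Bound}

\begin{lemma}[Termination]\label{lem:end}
After stage $R-1$, all vectors of $V$ are pinned, and their times are distinct.
\end{lemma}

\begin{proof}
By (I1), a vector that is still floating would satisfy $\|v\|_2^2\le2(n+1)B^{-R}$. This is less than $n^{-2}$, because $B^R\ge n^6$. But $V$ contains no such vector.

Times chosen in the same stage lie in different slots. A time chosen in stage $r$ is not on the level-$(r+4)$ grid, while all times chosen in earlier stages are.
\end{proof}

\begin{lemma}[Discrepancy bound]\label{lem:disc}
For every $s\in[0,1]$, we have $\|S_R(s)\|_2=O(\sqrt d)$.
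\end{lemma}

\begin{proof}
Fix a band $p$. Let $\Pi_p$ be the projection onto its coordinates, and let $d_p$ be their number. Let $t:=\max\{0,p-19\}$ be the first stage at which they are not fast. Denote by $\mathcal I$ the operation of linear interpolation from the level-$t$ grid. For $r<t$ we have $\mathcal IZ_r=Z_r$. Therefore
\begin{equation}\label{eq:decomp}
S_R=\mathcal IS_t+\sum_{r<t}(Y_r-\mathcal IY_r)+\sum_{r\ge t}Y_r+\sum_{r\ge t}Z_r ,
\end{equation}
where $r$ always ranges within $\{0,\ldots,R-1\}$. We bound the terms of \eqref{eq:decomp} in a coordinate $a$ of band $p$, except in case (iii), where we treat the band as a whole.

\begin{enumerate}
\item[(i)] \emph{The interpolant.} Coordinate $a$ of $\mathcal IS_t$ is at most $C_2+4$ in absolute value. This follows from (I2) if $t\ge1$, and from $S_0\equiv0$ if $t=0$.

\item[(ii)] \emph{Vectors pinned in stages $r\le t-5$.} Their times are distinct points of the level-$t$ grid. So on the closure of a level-$t$ cell, $\sum_{r\le t-5}Y_r$ is affine apart from at most one jump, by a single vector, at the right endpoint. Hence $\sum_{r\le t-5}(Y_r-\mathcal IY_r)$ has length at most $1$ everywhere.

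\item[(iii)] \emph{Vectors pinned in stages $t-4\le r\le p+5$.} Here $p-23\le r\le p+5$, so band $p$ is critical. By \eqref{eq:Y}, both $\Pi_pY_r$ and $\Pi_p(Y_r-\mathcal IY_r)$ have length at most $2(C_1+1)\sqrt{k_r}$ everywhere.

\item[(iv)] \emph{Vectors pinned in stages $r\ge p+6$.} Now $a$ is slow. By (I1), every level-$r$ cell has $\sum_{v\in V_J}v_a^2\le2B^{p+1-r}$. By Cauchy--Schwarz, any combination of at most $B^5/2$ vectors of $V_J$, with coefficients in $[-1,1]$, has coordinate $a$ bounded by $B^{(p+6-r)/2}$. This applies to $Y_r(s)$, and the sum of these bounds over $r\ge p+6$ is at most $2$.

\item[(v)] \emph{Floating vectors in stages $r\ge t$.} As $a$ is not fast, $g_i$ vanishes in coordinate $a$. Since $Z_r$ interpolates its values on the level-$(r+1)$ grid, \eqref{eq:erase} leaves only $\xi_i$ and $\rho_i$ to consider. The vectors $\rho_i$ contribute at most $\sum_{r<R}(B^{-1}+3B^{-r/2})\le5$. The vectors $\xi_i$ contribute at most $C_2$ in each of the at most $25$ stages with $t\le r\le p+5$. In later stages the estimate in (iv) applies to them, since each is a combination of at most $2D$ vectors of $V_J$, and they contribute at most $2$ in total.
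\end{enumerate}

All cases other than (iii) contribute $O(1)$ per coordinate. Thus
\[
\|\Pi_pS_R(s)\|_2\le O\big(\sqrt{d_p}\big)+\sum_{p-23\le r\le p+5}O\big(\sqrt{k_r}\big).
\]
The sum has at most $29$ terms, and each $r$ appears for at most $29$ bands. Squaring, summing over the bands and using \eqref{eq:sumk}, we conclude that
\[
\|S_R(s)\|_2^2=O\Big(\sum_pd_p+\sum_rk_r\Big)=O(d).\qedhere
\]
\end{proof}

\subsection{Putting Everything Together: Proof of Main Result}\label{sec:together}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $d\ge\log^7n$, apply Lemma \ref{lem:small} to the whole input. So assume that $d<\log^7n$.

Run the process of Section \ref{sec:process} on $V$. List the vectors of $V$ by increasing time, followed by the vectors that were set aside. The latter have total length at most $1$. As the input sums to zero, we get $\|\sigma(V)\|_2\le1$, and every partial sum that contains all of $V$ has length at most $1$. By Lemma \ref{lem:end}, every other partial sum equals $S_R(s)+s\,\sigma(V)$ for some $s\in[0,1]$. By Lemma \ref{lem:disc}, its length is $O(\sqrt d)$.

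It remains to bound the running time. Consider a nonempty cell $J$. Step 1 makes at most $B^5$ passes over $V_J$. Step 2 calls Lemma \ref{lem:small} on at most $B^5$ vectors in dimension at most $d\le B$, which takes expected time $2^{O(\log^8B)}$. Steps 3 and 4 take time $|V_J|\,\poly(B)$. To evaluate $g_i$ within this time, we pass to each cell the value of the trajectory at its left endpoint and the list of the at most $B^6$ vectors already pinned in it.

There are $R$ stages, and in each of them the sets $V_J$ are disjoint. The total expected time is therefore $nR\cdot2^{O(\log^8B)}$. Since $B=(\log n)^{O(1)}$, this is $n^{1+o(1)}$.
\end{proof}

We remark that Fact \ref{fact:exist} enters the analysis of the process only through \eqref{eq:Y}, which is used only in case (iii) above. If it is replaced by the classical prefix discrepancy bound $2k$ of \cite{BG81}, the same analysis still gives $O\big(\sqrt d\,(\log\log n)^{7/2}\big)$ for large $n$.

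\end{document}
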